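\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathop{\mathbb E}}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Pri}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\bs}{\backslash}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Lip}{\mathrm{Lip}}

\title{Joint equidistribution of sparse Kronecker and Farey points\\
on expanding horocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

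\begin{document}
\maketitle

\begin{abstract}
Let $\alpha$ have finite irrationality exponent $\kappa$. We show that the
first $M$ multiples of $\alpha$, placed on a closed horocycle of length
$M^\nu$, equidistribute in the unit tangent bundle of a congruence surface
whenever $0<\nu<2/(\kappa-2)$. This bound is optimal, and it allows every
$\nu$ if $\alpha$ is algebraic. The theorem of Marklof and Str\"ombergsson
requires $\nu<2$ even under the Ramanujan conjecture. We deduce that
irrational dilates of Farey fractions equidistribute below the critical
density. By the same method, we improve Weyl's inequality by a factor
$\exp(-c\ln N/\ln\ln N)$.
\end{abstract}

\section{Introduction}

The subject of this paper is the distribution of sparse finite subsets of
expanding closed horocycles, and its arithmetic consequences. Let
$G=\SL_2(\RR)$, let $\Ga$ be a congruence subgroup of $\SL_2(\ZZ)$, and let
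$\mu$ be the $G$-invariant probability measure on $\Ga\bs G$. For
$x,t\in\RR$, put
\[
n_-(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
\Phi^t=\begin{pmatrix}e^{-t/2}&0\\0&e^{t/2}\end{pmatrix},\qquad
z_t(x)=n_-(x)\,\Phi^t .
\]
The curve $x\mapsto\Ga z_t(x)$ is a closed horocycle whose length has order
$e^t$. By a theorem of Sarnak \cite{Sar}, it equidistributes towards $\mu$ as
$t\to+\infty$.

Parkkonen and Paulin \cite{PP} ask what happens when this curve is replaced
by a natural finite subset. They expect equidistribution when the number of
points per unit length tends to infinity, and a degenerate limit when this
number is too small. At constant density, they prove in pinched negative
curvature that Farey points equidistribute on a truncated stable leaf only,
extending a theorem of Marklof \cite{Mar1}. We work below this threshold.

The basic test case consists of the \emph{Kronecker points}
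$\Ga z_t(m\alpha)$ for $1\le m\le M$, where $\alpha$ is irrational and
$e^t=M^\nu$. They are sparse when $\nu>1$. Marklof and Str\"ombergsson
\cite{MS} proved that for each $\nu$, they equidistribute for almost every
$\alpha$. For a given number such as $\alpha=\sqrt2$, they obtained the range
$\nu<64/39$, and the range $\nu<2$ under the Ramanujan conjecture. As they
point out, the limit measures have no evident unipotent invariance, and bounds
on the absolute values of Fourier coefficients cannot give more. See also
\cite{BSY} for translates of rational points.

We determine the true range. Let $\|x\|$ be the distance from $x$ to $\ZZ$.
The \emph{irrationality exponent} of $\alpha$ is the infimum
$\kappa\in[2,+\infty]$ of the numbers $\kappa'$ such that
$\inf_{q\ge1}q^{\kappa'-1}\|q\alpha\|>0$. It equals $2$ for almost all
$\alpha$, and for all algebraic irrationals by Roth's theorem. We write
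$\Delta_x$ for the unit mass at $x$, and we agree that $1/0=+\infty$.

\begin{theo}\label{theo:intro}
Let $\alpha$ be an irrational number with finite irrationality exponent
$\kappa$, and let $0<\nu<\frac2{\kappa-2}$. If $M\to+\infty$ and
$t/\ln M\to\nu$, then for the narrow convergence of measures on
$\RR/\ZZ\times\Ga\bs G$,
\[
\frac1M\sum_{m=1}^M\Delta_{m\alpha}\otimes\Delta_{\Ga z_t(m\alpha)}
\;\longrightarrow\;dx\otimes\mu\,.
\]
\end{theo}

The conclusion is false for every $\nu>\frac2{\kappa-2}$, as observed in
\cite{MS}. Theorem \ref{theo:main} below is a uniform and quantitative
version, which also allows rational $\alpha$.

The proof rests on the following observation. Multiplication by a prime $p$ on
the horocycle is one of the $p+1$ branches of the Hecke correspondence. The
branch taken at a given point is decided by the reduction modulo $p$ of a
rational number of height $e^{O(t)}$ attached to that point. Two distinct such
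numbers agree modulo few primes. Hence any large family of points that is well
separated and avoids the cusps is, after multiplication by a typical prime,
dominated by a Hecke average up to a logarithmic factor. A large deviation
estimate for a second and much smaller prime factor of $m$ absorbs this loss.

Several ingredients are classical. The count of coincidences modulo primes is
Gallagher's larger sieve \cite{Gal}. Prime factors are extracted as in
K\'atai \cite{Kat} and Bourgain--Sarnak--Ziegler \cite{BSZ}. Playing a
non-concentration bound against large deviations is the scheme of Linnik's
ergodic method, see \cite{EMV}. Hecke translates by many primes were used to
prove non-concentration by Bourgain and Lindenstrauss \cite{BL}, and the
Hecke interpretation of the multiples of a real number appears in \cite{EFS}.
We use no measure classification, and our only spectral input is a classical
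bound for Hecke operators.

Let us return to the Farey fractions
$\F_Q=\{\frac aq:1\le a\le q\le Q,\ (a,q)=1\}$, with $e^t=Q^\nu$. The partial
equidistribution of \cite{Mar1,PP} takes place at $\nu=2$, and for $\nu>2$
these points all escape to the cusps. An irrational dilation removes this
threshold.

\begin{coro}\label{coro:farey}
Let $\alpha$ be an irrational number with finite irrationality exponent
$\kappa$, and let $0<\nu<\frac{2\kappa}{\kappa-2}$. If $Q\to+\infty$ and
$t/\ln Q\to\nu$, then for the narrow convergence of measures on
$\RR/\ZZ\times\Ga\bs G$,
\[
\frac1{|\F_Q|}\sum_{r\in\F_Q}\Delta_r\otimes\Delta_{\Ga z_t(\alpha r)}
\;\longrightarrow\;dx\otimes\mu\,.
\]
\end{coro}

At constant density, this is the incommensurable case of Marklof's theorem in
\cite{Mar2}.

Quadratic exponential sums are values of theta series on a horocycle, and
differencing a cubic sum produces such values at Kronecker points. Our method
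therefore applies to Weyl sums. Let $e(x)=e^{2\pi ix}$.

\begin{theo}\label{theo:weyl}
For all integers $k\ge3$ and all $\eps>0$, there exist $c,C>0$ with the
following property. Let $N\ge3$ be an integer, and let $g$ be a real
polynomial of degree $k$ whose leading coefficient $\alpha$ satisfies
$|\alpha-\frac aq|\le q^{-2}$, where $(a,q)=1$ and
$N^{1+\eps}\le q\le N^{k-1-\eps}$. Then
\[
\Big|\sum_{n=1}^Ne(g(n))\Big|\le
C\,N^{1-2^{1-k}}\exp\Big(-c\,\frac{\ln N}{\ln\ln N}\Big).
\]
\end{theo}

Weyl's inequality gives $N^{1-2^{1-k}+o(1)}$ in this range. It has been
superseded by Vinogradov's method for $k\ge6$, so the interest of Theorem
\ref{theo:weyl} lies in the degrees $3$, $4$ and $5$. For $k=3$, the best
general bound known to us is Vaughan's $N^{3/4}(\ln N)^{1/4+o(1)}$ for
monomials \cite{Vau1}. For monomials with a quadratic irrational coefficient,
Heath-Brown obtained power savings when $k=4$ and, under the $abc$ conjecture,
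when $k=3$ \cite{HB1,HB2}. Our saving exceeds every power of $\ln N$, but it
is not a power of $N$. We apply it to sums of eight cubes in Corollary
\ref{coro:cubes}.

\section{Background and definitions}

We write $A\ll B$ or $A=O(B)$ if $|A|\le CB$ for some constant $C$, and we
write $\EE$ for the average over a finite set. For $P\ge2$, let $\Pri(P)$ be
the set of primes in $]P,2P]$, so that $|\Pri(P)|\gg P/\ln P$. Let $\tau^*(X)$
be the largest number of divisors of a positive integer at most $X$. Recall
that $\tau^*(X)\le X^{O(1/\ln\ln X)}$ for large $X$.

Fix a left-invariant Riemannian distance on $G$, and let $B_r$ be the open
ball of radius $r$ about the identity. We view functions on $\Ga\bs G$ as
functions on $G$, and $\|f\|_\Lip$ is the sum of $\sup|f|$ and of the
Lipschitz constant of $f$. This norm is unchanged by left translations. Right
translation by $\Phi^u$ with $0\le u\le1$ multiplies it by $O(1)$.

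Let $\Ga_1(K)$ be the group of matrices in $\SL_2(\ZZ)$ that are upper
triangular and unipotent modulo $K$. Its index is at most $K^2$. We put
$X_K=\Ga_1(K)\bs G$, and we still denote its invariant probability measure by
$\mu$.

For $0<\delta\le1$, say that $g\in G$ is \emph{$\delta$-thick} if every
nonzero vector of the lattice $\ZZ^2g$ has supremum norm at least $\delta$.
Note that
\begin{equation}\label{eq:lattice}
\ZZ^2z_s(x)=\big\{\big(v\,e^{-s/2},\,(vx-u)\,e^{s/2}\big):u,v\in\ZZ\big\}.
\end{equation}
If $g$ is $\delta$-thick, then $\ZZ^2g$ has a basis of vectors of norm
$O(1/\delta)$. An element of $B_{2r}$ with $r\le1$ moves these vectors by
$O(r/\delta)$. If it preserves the lattice and $r/\delta^2$ is small, it is
therefore trivial. Hence there is an absolute constant $c_0>0$ such that, for
$\delta$-thick $g$ and $r\le c_0\delta^2$, the map $h\mapsto\Ga_1(K)gh$ is
injective on $B_r$, and
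\begin{equation}\label{eq:ball}
\mu(\Ga_1(K)\,gB_r)\gg K^{-2}r^3 .
\end{equation}
We take $c_0$ so small that the entries of $h-\mathrm{id}$ have absolute value
less than $1$ for $h\in B_{2c_0}$.

We next recall the Hecke operators. For $m>0$, let $a_m=\Phi^{-\ln m}$, so
that $a_mz_t(x)=z_{t-\ln m}(mx)$. Conjugation by $a_m$ multiplies the upper
right entry of a matrix by $m$, and divides the lower left entry by $m$. For a
prime $p\nmid K$ and $\ga\in\Ga_1(K)$, let $r_p(\ga)\in\PP^1(\FF_p)$ be the
class of the bottom row of $\ga$. The map $r_p$ is onto, and
$r_p(\ga)=r_p(\ga')$ exactly when $p$ divides the lower left entry of
$\ga\ga'^{-1}$. For a function $F$ on $X_K$ and $g\in G$, it follows that
$F(a_p\ga g)$ depends on $\ga$ only through $r_p(\ga)$. Its average over
$\PP^1(\FF_p)$ is $T_pF(g)$. We will use that, for all $K$ and $p\nmid K$,
\begin{equation}\label{eq:hecke}
\Big\|T_pF-\int F\,d\mu\Big\|_{L^2(X_K)}\le2\,p^{-1/4}\,\|F\|_{L^2(X_K)}\,.
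\end{equation}
This is the bound with exponent $1/4$ towards the Ramanujan conjecture
\cite{GJ}, the continuous spectrum being tempered; see also \cite{COU}.

When $P>K$ is given and $p\in\Pri(P)$, we put
\[
F_p(g)=F\big(a_p\,g\,\Phi^{\ln(p/P)}\big)\quad\text{and}\quad
A_pF(g)=T_pF\big(g\,\Phi^{\ln(p/P)}\big).
\]
Then $F_p(\ga g)$ depends on $\ga\in\Ga_1(K)$ only through $r_p(\ga)$, and its
average is $A_pF(g)$. The operator $A_p$ also satisfies \eqref{eq:hecke}, the
Lipschitz norms of $F_p$ and $A_pF$ are $O(\|F\|_\Lip)$, and
\begin{equation}\label{eq:dilate}
F(z_t(px))=F_p(z_{t+\ln P}(x))\,.
\end{equation}

We end this section with three elementary lemmas.

\begin{lemm}\label{lem:bohr}
Let $\alpha\in\RR$ and $0<\lambda<1$.
\begin{enumerate}
\item[(1)] Let $A>0$ and $B\ge1$. If $\|q\alpha\|>\lambda/B$ for
$1\le q\le\lambda A$, then the number of positive integers $q\le A$ with
$\|q\alpha\|\le1/B$ is $O(A/B+1/\lambda)$.
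\item[(2)] Let $s\ge0$, $J\ge1$ and $0<\delta\le1$. If
$\|q\alpha\|>\lambda e^{-s/2}$ for $1\le q\le\lambda Je^{s/2}$, then the
number of positive integers $j\le J$ such that $z_s(j\alpha)$ is not
$\delta$-thick is $O\big(\tau^*(Je^{s/2})\,(\delta^2J+1/\lambda)\big)$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The lattice $\{(q/A,B(q\alpha-u)):q,u\in\ZZ\}$ has covolume $B/A$, and its
successive minima satisfy $\lambda\le\lambda_1\le\lambda_2$. The number of its
points in $[-1,1]^2$ is
$\ll(1+1/\lambda_1)(1+1/\lambda_2)\ll1/\lambda+A/B$.

(2) By \eqref{eq:lattice}, such a $j$ divides a positive integer
$q=jv\le\delta Je^{s/2}$ with $\|q\alpha\|\le\delta e^{-s/2}$. Apply (1) with
$A=\delta Je^{s/2}$ and $B=e^{s/2}/\delta$.
\end{proof}

\begin{lemm}\label{lem:TK}
Let $\Q$ be a set of primes at most $\sqrt X$, and assume that
$H=\sum_{p\in\Q}1/p\ge1$. If $|u_m|\le1$ for all $m$, then
\[
\sum_{m\le X}u_m=\frac1H\sum_{p\in\Q}\ \sum_{n\le X/p}u_{pn}+O(X/\sqrt H\,).
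\]
\end{lemm}

\begin{proof}
Let $\omega(m)$ be the number of $p\in\Q$ dividing $m$. The double sum is
$\sum_{m\le X}\omega(m)u_m$. The Tur\'an--Kubilius inequality gives
$\sum_{m\le X}(\omega(m)-H)^2\ll XH$, and we conclude by Cauchy--Schwarz.
\end{proof}

The last lemma is the form of the larger sieve \cite{Gal} that we need.

\begin{lemm}\label{lem:sieve}
Let $C$ be a finite set and let $\Pri$ be a nonempty finite set of primes. For
$p\in\Pri$, let $r_p:C\to\PP^1(\FF_p)$ and $\phi_p:\PP^1(\FF_p)\to\CC$ be maps
with $\sum_r|\phi_p(r)|^2\le U$. Assume that for each $j\in C$, there are at
most $\Omega$ elements $j'\in C$ such that $r_p(j)=r_p(j')$ for more than
$\omega$ primes $p\in\Pri$. Then
\[
\EE_{p\in\Pri}\ \sum_{j\in C}|\phi_p(r_p(j))|\le
\sqrt U\,\Big(\sqrt{\Omega\,|C|}+|C|\sqrt{\omega/|\Pri|}\,\Big).
\]
\end{lemm}

\begin{proof}
Let $n_p(r)=|r_p^{-1}(r)|$. By Cauchy--Schwarz, the square of the left hand
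side is at most $U\,\EE_p\sum_rn_p(r)^2$. Counting the pairs $(j,j')$ with
$r_p(j)=r_p(j')$ gives
$\EE_p\sum_rn_p(r)^2\le\Omega|C|+|C|^2\omega/|\Pri|$.
\end{proof}

\section{Equidistribution of Kronecker points at every polynomial density}

The main result of this section is the following uniform version of Theorem
\ref{theo:intro}.

\begin{theo}\label{theo:main}
Let $\Ga$ be a congruence subgroup of $\SL_2(\ZZ)$ and let $0<\eps<1$. Let
$M\ge100$, let $\eps\ln M\le t\le\eps^{-1}\ln M$, and let $\alpha\in\RR$
satisfy
\begin{equation}\label{eq:dioph}
\|q\alpha\|>M^{\eps-1}e^{-t/2}\quad\text{for all integers }
1\le q\le M^\eps e^{t/2}.
\end{equation}
Then for every $\beta\in\RR$ and every bounded Lipschitz function $f$ on
$\Ga\bs G$ with $\int f\,d\mu=0$,
\[
\Big|\frac1M\sum_{m\le M}e(m\beta)\,f(z_t(m\alpha))\Big|\ll
\frac{\|f\|_\Lip}{\sqrt{\ln\ln\ln M}}\,,
\]
where the implied constant depends only on $\Ga$ and $\eps$.
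\end{theo}

We first prove the domination property announced in the introduction. The
points $x_j$ in it need not have any arithmetic structure.

\begin{prop}\label{prop:dom}
Let $P\ge2$, $K\le P^{1/100}$ and $s,\ell,\Omega\ge1$. Let $(x_j)_{j\in I}$ be
a finite family of real numbers such that for every $j\in I$,
\begin{enumerate}
\item[(a)] the element $z_s(x_j)$ is $P^{-1/100}$-thick,
\item[(b)] at most $\Omega$ indices $j'\in I$ satisfy
$\|x_j-x_{j'}\|\le e^{-s}$.
\end{enumerate}
Then for every $F:X_K\to[0,1]$ with $\|F\|_\Lip\le\ell$, we have, with an
absolute implied constant,
\[
\EE_{p\in\Pri(P)}\ \sum_{j\in I}F(z_{s-\ln P}(p\,x_j))\ll
\sqrt s\,\big(\|F\|_2+\ell\,P^{-1/100}\big)\,|I|+P\sqrt{\Omega\,|I|}\,.
\]
\end{prop}

\begin{proof}
Let $\rho=c_0P^{-1/50}$. Choose a maximal $\rho$-separated set among the
points $\Ga_1(K)z_s(x_j)$ of $X_K$. By (a) and \eqref{eq:ball}, the balls of
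radius $\rho/2$ about its elements have measure $\gg P^{-2/25}$. They are
disjoint, so there are $O(P^{2/25})$ of them. We obtain a partition of $I$
into $O(P^{2/25})$ classes $C$, and $P^{-1/100}$-thick elements $g_C\in G$,
such that
\[
z_s(x_j)=\ga_j\,g_C\,h_j\quad\text{for }j\in C,\quad\text{with }
\ga_j\in\Ga_1(K)\text{ and }h_j\in B_\rho\,.
\]
Fix a class $C$. Define $\phi_p$ on $\PP^1(\FF_p)$ by
$\phi_p(r_p(\ga))=F_p(\ga g_C)$. By \eqref{eq:dilate}, for $j\in C$,
\begin{equation}\label{eq:freeze}
F(z_{s-\ln P}(p\,x_j))=F_p(\ga_jg_Ch_j)=\phi_p(r_p(\ga_j))+O(\ell\rho).
\end{equation}

We have $\sum_r\phi_p(r)^2=(p+1)A_p(F^2)(g_C)$. The value $A_p(F^2)(g_C)$
differs by $O(\ell\rho)$ from the mean of $A_p(F^2)$ on $\Ga_1(K)g_CB_\rho$.
By \eqref{eq:ball}, \eqref{eq:hecke} and Cauchy--Schwarz, this mean is
$\|F\|_2^2+O(P^{1/25-1/4})$. Therefore
\begin{equation}\label{eq:U}
\sum_r\phi_p(r)^2\ll P\,\min\big\{1,\ \|F\|_2^2+\ell\,P^{-1/50}\big\}.
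\end{equation}

Let $j,j'\in C$, and write
$h_j^{-1}h_{j'}=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in
B_{2\rho}$. Then
\[
\ga_j\ga_{j'}^{-1}=n_-(x_j)
\begin{pmatrix}a&b\,e^{-s}\\c\,e^s&d\end{pmatrix}n_-(-x_{j'}).
\]
The lower left entry of this matrix is the integer $ce^s$, and $|c|<1$. If
$c\ne0$, then $r_p(\ga_j)=r_p(\ga_{j'})$ for at most $s/\ln P$ primes
$p\in\Pri(P)$. If $c=0$, then $a$ and $d$ are integers, hence equal to $1$,
and $x_j-x_{j'}+be^{-s}\in\ZZ$. By (b), this happens for at most $\Omega$
indices $j'$ when $j$ is given.

Lemma \ref{lem:sieve} thus applies with $\omega=s/\ln P$, and
$\omega/|\Pri(P)|\ll s/P$. With \eqref{eq:U}, it gives
\[
\EE_p\sum_{j\in C}\phi_p(r_p(\ga_j))\ll
\sqrt{P\,\Omega\,|C|}+\sqrt s\,\big(\|F\|_2+\ell P^{-1/100}\big)|C|\,.
\]
We sum over the classes, using \eqref{eq:freeze} and
$\sum_C\sqrt{|C|}\ll P^{1/25}\sqrt{|I|}$.
\end{proof}

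\begin{proof}[Proof of Theorem \ref{theo:main}]
We may assume that $\|f\|_\Lip=1$ and that $M$ is large in terms of $\Ga$ and
$\eps$. Let $\Ga$ contain the principal congruence subgroup of level $N_0$.
The function $f'(g)=f(a_{N_0}g)$ is invariant under $\Ga_1(N_0^2)$, has mean
zero, and satisfies $f(z_t(x))=f'(z_{t+\ln N_0}(x/N_0))$. The hypotheses
remain true when $(\alpha,t,\eps)$ is replaced by
$(\alpha/N_0,t+\ln N_0,\eps/2)$. We may therefore assume that
$\Ga=\Ga_1(K_0)$. Put
\[
u_m=e(m\beta)f(z_t(m\alpha)),\qquad k=\lceil(\ln M)^{1/2}\rceil,\qquad
\eta=(\ln M)^{-1/8}.
\]

\medskip\noindent{\bf Step 1.} We extract a small prime factor from $m$.

For every power $D$ of $2$ with $(\ln M)^6\le D\le\exp((\ln M)^{1/8})$, cut
$\Pri(D)$ into blocks $\B$ of $k$ consecutive primes, discarding an incomplete
last block. Let $\Q$ be the union of all the blocks. By Mertens's theorem,
$H=\sum_{d\in\Q}1/d\gg\ln\ln M$. For a block $\B\subset\Pri(D)$ and $d\in\B$,
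define $f_d$ as in Section 2, with $D$ in place of $P$, and let
\[
\Psi_\B=\sup_{\theta\in\RR}\Big|\EE_{d\in\B}e(d\theta)f_d\Big|\,.
\]
This is a function from $X_K$ to $[0,1]$, where $K=K_0\prod_{d\in\B}d$, and
$\|\Psi_\B\|_\Lip\ll1$. Note that $K\le\exp((\ln M)^{3/4})$. By
\eqref{eq:dilate},
\[
\Big|\sum_{d\in\B}u_{dn}\Big|\le k\,\Psi_\B(z_{t+\ln D}(n\alpha)).
\]

Apply Lemma \ref{lem:TK} to $\Q$. If $d_-$ and $d_+$ are the extreme elements
of $\B$, replacing the condition $n\le M/d$ by $n\le M/d_+$ for all $d\in\B$
removes at most $k(M/d_--M/d_++1)$ terms. The intervals $[d_-,d_+]$ are
disjoint, so the total number of terms removed is $O(kM/(\ln M)^6)$. Hence
\begin{equation}\label{eq:step1}
\Big|\sum_{m\le M}u_m\Big|\le\frac kH\sum_\B\ \sum_{n\le M/D}
\Psi_\B(z_{t+\ln D}(n\alpha))+O\Big(\frac M{\sqrt{\ln\ln M}}\Big).
\end{equation}
Now fix a block $\B\subset\Pri(D)$, and let $F=\max\{\Psi_\B-3\eta,0\}$. Since
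the sum of $k/D$ over all blocks is at most $2H$, it suffices by
\eqref{eq:step1} to prove that
\begin{equation}\label{eq:goal}
\sum_{n\le M/D}F(z_{t+\ln D}(n\alpha))\ll\frac{M/D}{\sqrt{\ln\ln\ln M}}\,.
\end{equation}

\medskip\noindent{\bf Step 2.} We show that
\begin{equation}\label{eq:small}
\|F\|_{L^2(X_K)}\ll(\ln M)^{-1}.
\end{equation}

A $\mu$-random point of $X_K$ may be written $\Ga_1(K)\ga g$, where $g$ is
uniform in a fundamental domain of $\Ga_1(K_0)$, and $\ga$ is independent of
$g$ and uniform in $\Ga_1(K)\bs\Ga_1(K_0)$. The group $\Ga_1(K_0)$ surjects
onto $\prod_{d\in\B}\SL_2(\FF_d)$, so the classes $r_d(\ga)$ for $d\in\B$ are
independent and uniform. Given $g$, the random variables $f_d(\ga g)$ are
therefore independent and bounded by $1$, with means $A_df(g)$.

By \eqref{eq:hecke} and Chebyshev's inequality, we have $|A_df(g)|\le\eta$ for
all $d\in\B$, outside a set of $g$ of measure at most
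$4kD^{-1/2}\eta^{-2}\ll(\ln M)^{-2}$. Fix $g$ outside this set. For each
$\theta$, Hoeffding's inequality, applied to the real and imaginary parts,
shows that $|\EE_{d\in\B}e(d\theta)f_d(\ga g)|>2\eta$ with probability at most
$4e^{-k\eta^2/4}$. This average is a periodic and $4\pi D$-Lipschitz function
of $\theta$. Letting $\theta$ run over a grid of $O(D/\eta)$ points, we find
that $\Psi_\B(\ga g)>3\eta$ with probability
\[
\ll D\,\eta^{-1}\exp\big(-\tfrac14(\ln M)^{1/4}\big)\ll(\ln M)^{-2}.
\]
Since $\|F\|_2^2\le\mu\{\Psi_\B>3\eta\}$, this proves \eqref{eq:small}.

\medskip\noindent{\bf Step 3.} We extract a large prime factor from $n$.

Let $P$ be a power of $2$ with $M^{1/\sqrt{\ln\ln M}}\le P\le M^{\eps/20}$.
Then both $K$ and $\tau^*(Me^{t/2})$ are at most $P^{1/100}$. Put
\[
J=\frac M{DP}\quad\text{and}\quad s=t+\ln(DP),
\]
so that $s\ll\ln M$ and $Je^{s/2}\le Me^{t/2}$. Let $I$ be the set of positive
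integers $j\le J$ such that $z_s(j\alpha)$ is $P^{-1/100}$-thick. By
\eqref{eq:dioph}, Lemma \ref{lem:bohr} (2) applies with $\lambda=M^{\eps-1}$.
The number of $j\le J$ outside $I$ is hence
\[
\ll P^{1/100}\big(P^{-1/50}J+M^{1-\eps}\big)\ll P^{-1/100}J\,.
\]
Lemma \ref{lem:bohr} (1), with $A=M$, $B=e^{t/2}$ and the same $\lambda$,
shows that the family $(j\alpha)_{j\in I}$ satisfies (b) with
$\Omega\ll Me^{-t/2}+M^{1-\eps}\ll M^{1-\eps/2}$. In particular,
$P\sqrt{\Omega J}\ll JM^{-\eps/8}$. Proposition \ref{prop:dom} and
\eqref{eq:small} now give
\[
\sum_{p\in\Pri(P)}\ \sum_{j\le J}F(z_{t+\ln D}(pj\alpha))\ll
\frac{|\Pri(P)|\,J}{\sqrt{\ln M}}\ll
\frac{M/D}{\sqrt{\ln M}}\sum_{p\in\Pri(P)}\frac1p\,.
\]
Let $\Q'$ be the union of the sets $\Pri(P)$ for these values of $P$. Then
$\sum_{p\in\Q'}1/p\gg\ln\ln\ln M$. Since $F\ge0$, Lemma \ref{lem:TK} applied
to $\Q'$ with $X=M/D$ yields \eqref{eq:goal}.
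\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:intro}]
Choose $\kappa'>\kappa$ with $\nu(\kappa'-2)<2$. For
$1\le q\le M^\eps e^{t/2}$, we have
\[
M^{1-\eps}e^{t/2}\,\|q\alpha\|\gg M^{1-\eps\kappa'}e^{-t(\kappa'-2)/2},
\]
which tends to infinity if $\eps$ is small. So the hypotheses of Theorem
\ref{theo:main} hold for some $\eps$ and all large $M$. The claimed limit is a
probability measure, hence it is enough to test the functions
$(x,g)\mapsto e(hx)f(g)$, where $h\in\ZZ$ and $f$ is either constant, or
bounded and Lipschitz with mean zero. The first case is the equidistribution
of $(m\alpha)$ modulo $1$. The second is Theorem \ref{theo:main} with
$\beta=h\alpha$.
\end{proof}

\noindent{\bf Remark.} Let us recall from \cite{MS} why the bound on $\nu$ is
optimal. Let $2+2/\nu<\kappa'<\kappa$. Infinitely many $q$ satisfy
$\|q\alpha\|\le q^{1-\kappa'}$. For such a $q$, take
$M=\lceil(q\ln q)^{2/\nu}\rceil$ and $t=\nu\ln M$. By \eqref{eq:lattice}, each
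lattice $\ZZ^2z_t(m\alpha)$ with $m\le M$ has a nonzero vector of norm at most
$\max\{qe^{-t/2},Me^{t/2}\|q\alpha\|\}$, which tends to $0$. So all the points
escape to the cusps. We make no claim at the endpoint $\nu=2/(\kappa-2)$, nor
for noncongruence lattices.

\section{Applications to Farey fractions and to Weyl sums}

\subsection{Farey approximation of the multiples of a number}

In arithmetic terms, Theorem \ref{theo:intro} says that a very short run of
multiples of a number such as $\sqrt2$ is approximated by fractions in the
same way as a random real number. Here is one instance.

\begin{coro}
Let $\alpha$ have irrationality exponent $2$, let $\eps>0$ and let
$0<c<\frac12$. As $Q\to+\infty$, the proportion of positive integers
$m\le Q^\eps$ such that $\min_{1\le v\le Q}\|vm\alpha\|\le c/Q$ tends to
$12c/\pi^2$.
\end{coro}

\begin{proof}
Let $t=2\ln Q$. By \eqref{eq:lattice}, the condition means that
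$\ZZ^2z_t(m\alpha)$ has a primitive vector in $]0,1]\times[-c,c]$. A
unimodular lattice has at most one such vector, as $2c<1$. By Siegel's mean
value formula, the set of lattices having one has measure $2c/\zeta(2)$, and
its boundary has measure zero. Apply Theorem \ref{theo:intro} with
$\nu=2/\eps$.
\end{proof}

\subsection{Equidistribution of dilated Farey fractions below the critical
density}

\begin{proof}[Proof of Corollary \ref{coro:farey}]
Since $\F_Q$ equidistributes modulo $1$, it is enough to consider $h\in\ZZ$
and a bounded Lipschitz function $f$ with mean zero. Let
$S_q=\sum_{a=1}^qe(ha/q)f(z_t(a\alpha/q))$. By M\"obius inversion,
\[
\Big|\sum_{r\in\F_Q}e(hr)f(z_t(\alpha r))\Big|\le\sum_{q\le Q}\frac Qq\,|S_q|\,.
\]
As $|\F_Q|\gg Q^2$, it suffices to show that $S_q=o(q)$, uniformly for all but
$o(Q)$ integers $q\in[Q/\ln Q,Q]$.

Choose $\kappa'>\kappa$ and $0<\eps<\frac14$ with
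$\nu(\frac12-\frac1{\kappa'})<1-3\eps$ and $4\eps<\nu<\frac1{2\eps}$. Put
$T=e^{t/2}$. Theorem \ref{theo:main}, applied to $\alpha/q$ with $M=q$, gives
$S_q=o(q)$ unless \eqref{eq:dioph} fails. In that case, there are integers
$1\le v\le Q^\eps T$ and $u$ such that $|v\alpha-qu|\le Q^\eps/T$. For large
$Q$, the integer $qu$ is nonzero and determined by $v$, so each $v$ accounts
for $Q^{o(1)}$ values of $q$.

Since $\|v\alpha\|\gg v^{1-\kappa'}$, Lemma \ref{lem:bohr} (1) applies with
$A=Q^\eps T$, $B=Q^{-\eps}T$ and $\lambda=c\,Q^{-\eps}T^{2/\kappa'-1}$, for a
small constant $c>0$. The number of possible $v$ is therefore
$\ll Q^{2\eps}+Q^\eps T^{1-2/\kappa'}\ll Q^{1-2\eps}$.
\end{proof}

\subsection{Theta series at Kronecker points and Weyl's inequality}

We begin with cubic sums. The hypothesis below is \eqref{eq:dioph} with
$M=e^{t/2}=N$. The proof follows the plan of Section 3, with two changes. The
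transformation formula for theta series replaces the Hecke bound. Also, the
differencing step lets us prescribe the small factors $d$, and the better
saving comes from taking many divisors of one integer.

\begin{prop}\label{prop:cubic}
For every $0<\eps<1$ there is $c>0$ such that the following holds. Let
$N\ge3$, and assume that
\begin{equation}\label{eq:minor}
\|q\alpha\|>N^{\eps-2}\quad\text{for all integers }1\le q\le N^{1+\eps}.
\end{equation}
Then for all $\beta,\ga\in\RR$ and every interval $I\subset[1,N]$,
\[
\sum_{n\in I}e(\alpha n^3+\beta n^2+\ga n)\ll
N^{3/4}\exp\Big(-c\,\frac{\ln N}{\ln\ln N}\Big),
\]
where the implied constant depends only on $\eps$.
\end{prop}

\begin{proof}
We assume $N$ large. Let $w(n)=e^{-\pi n^2/(2N^2)}$. By partial summation, the
function $\theta\mapsto\sum_{n\in I}w(n)^{-1}e(-n\theta)$ has norm $O(\ln N)$
in $L^1(\RR/\ZZ)$. By Fourier inversion, it is enough to bound
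\[
S=\sum_{n\in\ZZ}w(n)\,e(\alpha n^3+\beta n^2+\ga n)
\]
uniformly in $\beta$ and $\ga$.

Let $P=N^{\eps/100}$ and $\delta=P^{-1/100}$. Let $L$ be the product of the
odd primes up to $\frac1{200}\ln P$, so that $L\le P^{1/100}$. By the
pigeonhole principle, there is $D\in[1,L]$ such that the set $\D$ of divisors
of $L$ in $]D,2D]$ satisfies
\begin{equation}\label{eq:sizeD}
\ln|\D|\gg\frac{\ln N}{\ln\ln N}\,.
\end{equation}
Put $R=DP$ and $J=N(\ln N)/R$. In what follows, $d\in\D$, $p\in\Pri(P)$ and
$m=dp$, so that $R<m\le4R$.

\medskip\noindent{\bf Step 1.} We difference along the multiples of $2m$.

Split $S$ into residue classes modulo $2m$, apply Cauchy--Schwarz, and write
two congruent integers as $n\pm mj$. This gives
$|S|^2\le2R\sum_{j\in\ZZ}\psi_j(m)\vartheta_j(m)$, where
\begin{align*}
\psi_j(m)&=\frac mR\,e^{-\pi m^2j^2/N^2}\,e(2\alpha j^3m^3+2\ga jm),\\
\vartheta_j(m)&=\sum_{n\in\ZZ}e^{-\pi n^2/N^2}\,
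e\big(m(6\alpha j\,n^2+4\beta j\,n)\big).
\end{align*}
The terms $j$ and $-j$ are conjugate, and those with $|j|>J$ are negligible.
Averaging over $d$ and $p$, we get
\begin{equation}\label{eq:diff}
|S|^2\ll RN+R\sum_{1\le j\le J}\EE_p\Big|\EE_d\psi_j(dp)\,\vartheta_j(dp)\Big|\,.
\end{equation}

Expanding the square and applying Poisson summation in $n$ gives
\begin{align*}
|\vartheta_j(m)|^2&\ll N\sum_{h\in\ZZ}e^{-\pi h^2/(2N^2)}\,
e^{-\pi N^2\|12mjh\alpha\|^2/2}\\
&\ll N+N\,\big|\{1\le h\le N\ln N:\|12mjh\alpha\|\le N^{-1}\ln N\}\big|\,.
\end{align*}
By \eqref{eq:minor}, Lemma \ref{lem:bohr} (1) applies to $12m\alpha$ with
$A=JN\ln N$, $B=N/\ln N$ and $\lambda=N^{\eps/2-1}$. With the divisor bound,
it shows that $\sum_{1\le j\le J}|\vartheta_j(m)|^2\ll JN^{1+o(1)}$ for each
$m$. By Cauchy--Schwarz, any set of pairs $(j,p)$ of proportion $O(\delta)$
therefore contributes $O(\delta^{1/3}N^{3/2})$ to \eqref{eq:diff}, and may be
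discarded.

\medskip\noindent{\bf Step 2.} We transform the theta series $\vartheta_j(m)$.

Let $Q=N\sqrt R$. Apply Lemma \ref{lem:bohr} (2) to $6\alpha$ with
$\lambda=N^{\eps/2-1}$. It shows that $z_{2\ln Q}(6\alpha j)$ is
$\delta$-thick for all but $O(\delta J)$ values of $j\le J$, and we discard
the exceptions. For the remaining $j$, the lattice \eqref{eq:lattice} has a
basis of vectors of norm $O(1/\delta)$, given by pairs $(u_1,v_1)$ and
$(u_2,v_2)$ with $v_1\ge|v_2|$. The lattice is unimodular, so
$v_1\gg\delta Q$. As $v_1$ and $v_2$ are coprime, there is an integer
$2\le h\le2L+1$ such that $v=v_2+hv_1$ is prime to $2L$. With $u=u_2+hu_1$, we
have
\begin{equation}\label{eq:uv}
(v,2Lu)=1,\qquad\delta Q\ll v\ll\frac{LQ}\delta\,,\qquad
|6\alpha jv-u|\ll\frac L{\delta Q}\,.
\end{equation}
Only $O(1)$ primes $p\in\Pri(P)$ divide $v$, and we discard these pairs
$(j,p)$. Thus $(m,v)=1$.

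Define integers $a,b$ and real numbers $\eta,\zeta,V$, all depending on $j$,
by
\begin{gather*}
4ua\equiv1\bmod v,\quad0\le a<v,\qquad4\beta jv=b+\eta,\quad0\le\eta<1,\\
6\alpha j=\frac uv+\frac\zeta{N^2}\,,\qquad V=\frac vN\,.
\end{gather*}
By \eqref{eq:uv}, we have $|\zeta|\ll L/(\delta^2R)$, so $|\zeta|\le\frac12$.
The reduced fraction $a/v$ determines $j$. Indeed, if $j$ and $j'$ give the
same fraction, they give the same $u/v$ modulo $1$. Then
$\|6(j-j')\alpha\|\le N^{-2}$, and $j=j'$ by \eqref{eq:minor}.

Let $Z=1-2im\zeta$. Poisson summation modulo $v$ gives
\[
\vartheta_j(m)=\frac N{v\sqrt Z}\sum_{l\in\ZZ}
\exp\Big(-\frac{\pi(l-m\eta)^2}{V^2Z}\Big)
\sum_{n\bmod v}e\Big(\frac{mu\,n^2+(mb+l)\,n}v\Big).
\]
Let a bar denote an inverse modulo the denominator. The Gauss sum on the right
equals
$\varepsilon_v\sqrt v\,\big(\frac{mu}v\big)\,e\big(-a\bar m(mb+l)^2/v\big)$,
where $\varepsilon_v\in\{1,i\}$ and $\big(\frac\cdot v\big)$ is the Jacobi
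symbol. Using $\frac{\bar m}v+\frac{\bar v}m\equiv\frac1{mv}\bmod1$, we obtain
\begin{equation}\label{eq:theta}
\psi_j(m)\,\vartheta_j(m)=\varepsilon_v\Big(\frac{mu}v\Big)\sqrt N\
\sum_{l\in\ZZ}c_j(m,l)\,e\Big(\frac{a\bar v\,l^2}m\Big),
\end{equation}
where
\[
c_j(m,l)=\frac{\psi_j(m)}{\sqrt{VZ}}\,
\exp\Big(-\frac{\pi(l-m\eta)^2}{V^2Z}\Big)\,
e\Big(-\frac{ab^2}v\,m-\frac{2ab}v\,l-\frac av\,\frac{l^2}m\Big).
\]
Let $W=V|Z|$. By \eqref{eq:uv}, we have
$\delta\sqrt R\ll V\le W\ll L\sqrt R/\delta$. Hence
\begin{equation}\label{eq:csize}
|c_j(m,l)|\le4\,W^{-1/2}\,e^{-\pi(l-m\eta)^2/W^2}\quad\text{and}\quad
P^{0.48}\le V\le W\le P^{0.53}.
\end{equation}
In particular, the terms with $|l|>5R$ in \eqref{eq:theta} are negligible.

\medskip\noindent{\bf Step 3.} We fix all the data except $a/v$ modulo $p$.

The coefficient $c_j(m,l)$ depends on $j$ only through $V\in[1,P]$ and through
seven numbers in $[-1,1]$. These are $j/N$, $\zeta$, $\eta$, $a/v$ and the
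fractional parts of $2\alpha j^3$, $2\ga j-ab^2/v$ and $2ab/v$. For $m\le4R$
and $|l|\le5R$, its partial derivatives in these eight variables are $O(R^3)$
on $[1,P]\times[-1,1]^7$. Cut this box into cubes of side $P^{-6}$. Sort the
indices $j$ according to their cube, to $v$ modulo $4L$ and to $a$ modulo $L$.
This gives at most $P^{50}$ classes $C$.

Fix a class $C$ and $j_0\in C$, and let $\eta_0$ be the value of $\eta$ at
$j_0$. We have
\[
e\Big(\frac{a\bar v\,l^2}{dp}\Big)=
e\Big(\frac{a\,\overline{vp}\,l^2}d\Big)\,
e\Big(\frac{a\bar v\,\bar d\,l^2}p\Big).
\]
The number
$\chi(d,p,l)=\big(\frac dv\big)\,e\big(a\,\overline{vp}\,l^2/d\big)$ has
modulus $1$ and is the same for all $j\in C$. Let $r_p(j)\in\PP^1(\FF_p)$ be
the reduction of $a/v$. Put $\phi_p(\infty)=0$ and, for $r\in\FF_p$,
\[
\phi_p(r)=\EE_d\ \sum_{|l-dp\eta_0|\le P^{0.54}}
\chi(d,p,l)\,c_{j_0}(dp,l)\,e\Big(\frac{r\,\bar d\,l^2}p\Big).
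\]
Replacing $c_j$ by $c_{j_0}$ changes the sum in \eqref{eq:theta} by
$O(R^4P^{-6})$, and the truncation in $l$ is harmless by \eqref{eq:csize}. For
$j\in C$ and $p\nmid v$, we therefore have
\begin{equation}\label{eq:frozen}
\Big|\EE_d\psi_j(dp)\,\vartheta_j(dp)\Big|=
\sqrt N\,\big(|\phi_p(r_p(j))|+O(1/P)\big).
\end{equation}

\medskip\noindent{\bf Step 4.} We bound the second moment of $\phi_p$ and
apply the larger sieve.

By orthogonality, with $l$ and $l'$ in the above intervals of length
$2P^{0.54}$,
\[
\frac1p\sum_r|\phi_p(r)|^2\le\EE_{d,d'}\ \sum_{d'l^2\equiv d\,l'^2\bmod p}
|c_{j_0}(dp,l)\,c_{j_0}(d'p,l')|\,.
\]
If $d=d'$, each $l$ is paired with at most two values of $l'$. The inner sum
is then at most $2\sum_l|c_{j_0}(dp,l)|^2\ll1$, by \eqref{eq:csize}.

Let $d\ne d'$. The solutions of $d'l^2\equiv d\,l'^2\bmod p$ form the union of
at most two subgroups of $\ZZ^2$. Since $d$ and $d'$ are distinct and
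squarefree, a nonzero solution has $d'l^2-d\,l'^2\ne0$. Its supremum norm is
therefore at least $\sqrt{p/L}\ge P^{0.495}$. So our square of side
$2P^{0.54}$ contains $O(P^{0.09})$ solutions, each contributing
$O(P^{-0.48})$. As $|\D|\le L\le P^{0.01}$, we conclude that
\[
\sum_r|\phi_p(r)|^2\ll P/|\D|\,.
\]

Let $j\ne j'$ give the fractions $a/v$ and $a'/v'$. If $r_p(j)=r_p(j')$, then
$p$ divides $av'-a'v$, which is nonzero by Step 2 and at most $N^3$ in
absolute value. Lemma \ref{lem:sieve} thus applies with $\Omega=1$ and
$\omega=3\ln N/\ln P$. Summing over the classes and using $P^{51}\le J$, we
get
\[
\sum_C\EE_p\sum_{j\in C}|\phi_p(r_p(j))|\ll
\sqrt{\frac P{|\D|}}\,\Big(\sqrt{P^{50}J}+J\sqrt{\frac{\ln N}P}\,\Big)\ll
J\sqrt{\frac{\ln N}{|\D|}}\,.
\]
By \eqref{eq:diff} and \eqref{eq:frozen}, it follows that
\[
|S|^2\ll N^{3/2}\big((\ln N)^{3/2}\,|\D|^{-1/2}+\delta^{1/3}\big).
\]
With \eqref{eq:sizeD}, this proves the proposition.
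\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:weyl}]
We may assume that $\eps\le\frac12$ and that $N$ is large. Let $\eps'=\eps/4$.
If $k=3$ and $1\le q'\le N^{1+\eps'}$, then $q'\le q/2$, so
$\|q'\alpha\|\ge\frac1{2q}>N^{\eps'-2}$. Hence Proposition \ref{prop:cubic}
applies.

Let $k\ge4$, and let $S$ be the sum to be estimated. Differencing $k-3$ times
gives
\[
|S|^{2^{k-3}}\ll N^{2^{k-3}-k+2}\sum_h|S_h|\,.
\]
Here $h$ runs over the vectors of $\ZZ^{k-3}$ with $|h_i|<N$, and $S_h$ is the
exponential sum, over a subinterval of $[1,N]$, of a polynomial of degree at
most $3$ with cubic coefficient $\alpha_h=\frac{k!}6h_1\cdots h_{k-3}\alpha$.
Call $h$ \emph{bad} if $\alpha_h$ fails \eqref{eq:minor} with $\eps'$ in place
of $\eps$.

If $h$ is bad and has no zero coordinate, then $h_1\cdots h_{k-3}$ divides a
positive integer $n\ll N^{k-2+\eps'}$ with $\|n\alpha\|\le N^{\eps'-2}$. The
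number of such $n$ is
\[
\ll\big(N^{k-2+\eps'}/q+1\big)\big(qN^{\eps'-2}+1\big)\ll N^{k-3-3\eps/4}.
\]
So there are $O(N^{k-3-\eps/2})$ bad vectors in all. Two further differencings,
as in the usual proof of Weyl's inequality \cite[Chap.~2]{Vau2}, give
\[
\sum_h|S_h|^4\ll N\sum_{|h_1|,\dots,|h_{k-1}|<N}
\min\big\{N,\|k!\,h_1\cdots h_{k-1}\alpha\|^{-1}\big\}\ll N^{k+o(1)}.
\]
By H\"older's inequality, the bad vectors contribute
$O(N^{k-3+3/4-\eps/4})$ to $\sum_h|S_h|$. We apply Proposition
\ref{prop:cubic} to the others, and the theorem follows.
\end{proof}

We finish with an application to Waring's problem. Let $r_8(n)$ be the number
of ordered representations of $n$ as a sum of eight positive cubes, and let
$\mathfrak S(n)$ be the associated singular series. The asymptotic formula for
$r_8(n)$ is due to Vaughan \cite{Vau1}. His error term, and its refinement by
Boklan \cite{Bok}, save a fixed power of $\ln n$.

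\begin{coro}\label{coro:cubes}
There exists $c>0$ such that, with $\Gamma$ now denoting Euler's function,
\[
r_8(n)=\frac{\Gamma(4/3)^8}{\Gamma(8/3)}\,\mathfrak S(n)\,n^{5/3}
+O\Big(n^{5/3}\exp\Big(-c\,\frac{\ln n}{\ln\ln n}\Big)\Big).
\]
\end{coro}

\begin{proof}
Let $N=\lfloor n^{1/3}\rfloor$ and $S(\alpha)=\sum_{x=1}^Ne(\alpha x^3)$. Let
$\mathfrak M\subset\RR/\ZZ$ be the set of $\alpha$ with
$\|q\alpha\|\le N/(6n)$ for some $1\le q\le N/6$. By \cite[Thm.~4.4]{Vau2},
the integral of $S(\alpha)^8e(-n\alpha)$ over $\mathfrak M$ equals the stated
main term, with a power saving error.

Let $\alpha\notin\mathfrak M$. If \eqref{eq:minor} fails with
$\eps=\frac1{10}$, there are coprime $a,q$ such that $H=q+N^3|q\alpha-a|$
satisfies $N\ll H\ll N^{11/10}$. Then \cite[Thms.~4.1 and 4.2]{Vau2} give
$S(\alpha)\ll NH^{-1/3}+H^{1/2+o(1)}\ll N^{2/3}$. So the bound of Proposition
\ref{prop:cubic} holds everywhere outside $\mathfrak M$. Since
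$\int_0^1|S|^4\ll N^2$ by \cite{Hoo}, the integral of $|S|^8$ outside
$\mathfrak M$ is $O(N^5\exp(-c\ln N/\ln\ln N))$ for some $c>0$.
\end{proof}

{\small
\begin{thebibliography}{Mar2}

\bibitem[Bok]{Bok} K.~D.~Boklan. \emph{A reduction technique in Waring's
problem, I}. Acta Arith. {\bf 65} (1993) 147--161.

\bibitem[BL]{BL} J.~Bourgain and E.~Lindenstrauss. \emph{Entropy of quantum
limits}. Comm. Math. Phys. {\bf 233} (2003) 153--171.

\bibitem[BSZ]{BSZ} J.~Bourgain, P.~Sarnak and T.~Ziegler. \emph{Disjointness
of Moebius from horocycle flows}. Dev. Math. {\bf 28}, Springer, 2013, 67--83.

\bibitem[BSY]{BSY} C.~Burrin, U.~Shapira and S.~Yu. \emph{Translates of
rational points along expanding closed horocycles on the modular surface}.
Math. Ann. {\bf 382} (2022) 655--717.

\bibitem[COU]{COU} L.~Clozel, H.~Oh and E.~Ullmo. \emph{Hecke operators and
equidistribution of Hecke points}. Invent. Math. {\bf 144} (2001).

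\bibitem[EFS]{EFS} M.~Einsiedler, L.~Fishman and U.~Shapira.
\emph{Diophantine approximations on fractals}. Geom. Funct. Anal. {\bf 21}
(2011) 14--35.

\bibitem[EMV]{EMV} J.~Ellenberg, Ph.~Michel and A.~Venkatesh. \emph{Linnik's
ergodic method and the distribution of integer points on spheres}. In
``Automorphic representations and $L$-functions'', Tata Inst. Fund. Res.,
2013.

\bibitem[Gal]{Gal} P.~X.~Gallagher. \emph{A larger sieve}. Acta Arith.
{\bf 18} (1971) 77--81.

\bibitem[GJ]{GJ} S.~Gelbart and H.~Jacquet. \emph{A relation between
automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}. Ann.
Sci. \'Ecole Norm. Sup. {\bf 11} (1978) 471--542.

\bibitem[HB1]{HB1} D.~R.~Heath-Brown. \emph{Bounds for the cubic Weyl sum}.
J. Math. Sci. {\bf 171} (2010) 813--823.

\bibitem[HB2]{HB2} D.~R.~Heath-Brown. \emph{Bounds for the quartic Weyl sum}.
Preprint, 2023.

\bibitem[Hoo]{Hoo} C.~Hooley. \emph{On the numbers that are representable as
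the sum of two cubes}. J. reine angew. Math. {\bf 314} (1980) 146--173.

\bibitem[Kat]{Kat} I.~K\'atai. \emph{A remark on a theorem of H.~Daboussi}.
Acta Math. Hungar. {\bf 47} (1986) 223--225.

\bibitem[Mar1]{Mar1} J.~Marklof. \emph{The asymptotic distribution of
Frobenius numbers}. Invent. Math. {\bf 181} (2010) 179--207.

\bibitem[Mar2]{Mar2} J.~Marklof. \emph{Horospheres and Farey fractions}.
Contemp. Math. {\bf 532} (2010) 97--106.

\bibitem[MS]{MS} J.~Marklof and A.~Str\"ombergsson. \emph{Equidistribution of
Kronecker sequences along closed horocycles}. Geom. Funct. Anal. {\bf 13}
(2003) 1239--1280.

\bibitem[PP]{PP} J.~Parkkonen and F.~Paulin. \emph{Joint partial
equidistribution of Farey rays in negatively curved manifolds and trees}.
arXiv:2212.09123.

\bibitem[Sar]{Sar} P.~Sarnak. \emph{Asymptotic behavior of periodic orbits of
the horocycle flow and Eisenstein series}. Comm. Pure Appl. Math. {\bf 34}
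(1981) 719--739.

\bibitem[Vau1]{Vau1} R.~C.~Vaughan. \emph{On Waring's problem for cubes}.
J. reine angew. Math. {\bf 365} (1986) 122--170.

\bibitem[Vau2]{Vau2} R.~C.~Vaughan. \emph{The Hardy--Littlewood method}.
Second edition, Cambridge Tracts in Math. {\bf 125}, 1997.

\end{thebibliography}
}

\end{document}
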